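# Real-analytic Berger domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the coexistence of infinitely many sinks is locally typical, in the sense of Kolmogorov, for real-analytic diffeomorphisms in every dimension $d\ge3$. For each $k$ we construct an open set of analytic diffeomorphisms of $\mathbb T^d$ in which a generic analytic $k$-parameter family has infinitely many sinks at every parameter value. Moreover, the same sinks persist over the whole parameter domain. The proof uses a nearly-affine blender system whose translations are dense in a space of holomorphic functions of the parameter.

**Keywords.** blender, homoclinic tangency, Newhouse phenomenon, Kolmogorov typicality, analytic family.

**AMS subject classification.** 37C20, 37C29, 37D30, 37G25.

## 1. Introduction

A *sink* is a periodic orbit whose multipliers all lie in the open unit disc. Newhouse [New74] found open sets of diffeomorphisms in which a Baire generic map has infinitely many sinks. Since a residual set can have measure zero, it was conjectured that this behaviour is negligible in the sense of Kolmogorov: in a generic finite-parameter family, almost every map should have finitely many attractors (Pugh and Shub [PS96]; see also Palis [Pal00]). Open sets of the following kind are counterexamples.

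**Definition 1.1** (Berger domains). An open set of $k$-parameter families is a *Berger domain* if it contains a residual set of families that have infinitely many sinks at every parameter value.

Berger [Ber16, Ber17] constructed such domains for diffeomorphisms in dimension at least three, among families of finite smoothness in the parameter. Berger, Crovisier and Pujals [BCP22] obtained a germ version near certain cycles of surface endomorphisms, again in finite smoothness, and listed the analytic case as an open problem. Mints and Turaev [MT26] recently produced analytic families with tangencies that unfold arbitrarily slowly at one parameter value. They note that the typicality of infinitely many sinks is still completely open in the analytic case [MT26, Section 1.4]. Here we settle it in dimension at least three.

We use the usual Banach spaces of analytic maps. Fix $\rho>0$. Let $\mathcal E$ be the space of maps $f:\{|\operatorname{Im}|\le\rho\}\subset\mathbb C^d\to\mathbb C^d$ that are continuous, holomorphic in the interior, and such that $f-\mathrm{id}$ is $\mathbb Z^d$-periodic. We give it the uniform distance. A map is *real* if it preserves $\mathbb R^d$, in which case it acts on $\mathbb T^d$.

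Let $\Omega\subset\mathbb C^k$ be a compact convex set with non-empty interior, invariant under complex conjugation, and put $\Omega_{\mathbb R}=\Omega\cap\mathbb R^k$. An *analytic family* is a continuous map $\Omega\ni a\mapsto f_a\in\mathcal E$, holomorphic in the interior, with $f_a$ real for $a\in\Omega_{\mathbb R}$. Families also carry the uniform distance. For an open set $\mathcal U\subset\mathcal E$, the families with values in $\mathcal U$ form a Baire space $\mathcal U_\Omega$.

**Theorem 1.** *For every $d\ge3$, $k\ge1$ and $\rho>0$ there is an open ball $\mathcal U\subset\mathcal E$, centered at a real map and whose real elements are diffeomorphisms of $\mathbb T^d$, such that $\mathcal U_\Omega$ is a Berger domain for every $\Omega$. More precisely, a generic family in $\mathcal U_\Omega$ has a sequence of sinks, with periods tending to infinity, each of which exists for all $a\in\Omega_{\mathbb R}$ and depends continuously on $a$.*

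**Remark 1.2.** Thus the analytic form of the Pugh–Shub conjecture is false. The family is only required to take values in $\mathcal U$; no condition is imposed on its dependence on $a$. The set $\mathcal U$ depends on $k$. We make no claim about surface diffeomorphisms.

### 1.1. Persistence of tangencies: from jets to functions

The known constructions use *parablenders*, a parametric version of the blenders of Bonatti and Díaz [BD96]; see also [BR21]. A parablender provides, at each parameter value, a tangency whose splitting function vanishes to a fixed finite order. A bump function in the parameter then makes the tangency persist on a small ball, and finitely many balls cover the parameter domain.

An analytic perturbation cannot be localized in this way. If the splitting function vanishes on a ball, then it vanishes identically. We therefore create one tangency for all parameters at once.

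**Theorem 2.** *In Theorem 1, the maps in $\mathcal U$ have a saddle fixed point $O$, and the following families are dense in $\mathcal U_\Omega$: those for which $O$ has a quadratic homoclinic tangency at every $a\in\Omega_{\mathbb R}$, with the point of tangency depending continuously on $a$.*

Theorems 1 and 2 are proved in Section 5.4.

### 1.2. Mechanism and comparison with earlier constructions

Our starting point is the *nearly-affine blender system* of Li [Li24], which comes from the work of Li and Turaev [LT24] on heterodimensional cycles. It is an infinite collection of return maps with central parts close to $x\mapsto A_ix+B_i$, where $|A_i|$ is close to a constant and the numbers $B_i$ are dense in an interval. We construct such a system with the $B_i$ dense in a ball of *functions of the parameter*. Theorem 3 in Section 2 shows that every polynomial with dyadic coefficients in certain multipliers $\alpha_j(a)$ is realized, in the limit, as the central position of an unstable curve. Polynomial approximation then lets us follow the position of a fold on all of $\Omega$.

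The obstacle is the control of $A_i$. Near a cycle, $A_i$ is essentially a product $\lambda^p\gamma^q$ of a contraction and an expansion. For one map, $p$ and $q$ can be chosen to balance it. For a family, $\lambda(a)^p\gamma(a)^q$ is in general exponentially large or small somewhere in $\Omega$.

We remove this drift by feedback. An error in a multiplier is converted into a small translation. The translation is amplified and passed through a nonlinear map, which converts it back into a multiplier of the opposite sign. The itinerary that does this is the same for all nearby maps. As with the arrayed blenders of [Li24], the construction is driven by a reproducing lemma that never terminates. In our case the object being reproduced is the generating set of maps itself, each time with smaller errors.

Words that cancel unknown systematic errors are familiar in quantum control [KLV10] and in the inverse-free Solovay–Kitaev theorem [BG21], and we borrow this principle from there. Those works cancel errors by averaging over a group, which cannot remove a dilation error in the affine group; this is why we need nonlinear feedback. Steering a whole family of systems by polynomial approximation is an idea from ensemble control [LK06].

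Section 2 states Theorem 3. Section 3 proves the reproducing lemma for functions of one variable, and Section 4 deduces Theorem 3. Section 5 applies it to diffeomorphisms.

## 2. Polynomial blenders

Write $\mathbb D(r)=\{u\in\mathbb C:|u|<r\}$. Fix $m\ge1$ and the alphabet
$$\mathcal A=\{D,\bar D,E,\bar E,Z,\bar Z,A_1,\bar A_1,\dots,A_m,\bar A_m,R,S,T\}.$$
The letters other than $R,S,T$ are *paired*, with $\bar{\bar g}=g$. For $h_0>0$ and $t\in\mathbb D(1/2)^m$, the *model maps* are
$$
\begin{gathered}
D(x)=2x,\qquad E(x)=3x,\qquad Z(x)=h_0x,\qquad A_j(x)=e^{t_j}x,\qquad \bar g=g^{-1}\ \text{for these letters},\\
R(x)=-x,\qquad S(x)=4(e^{x/4}-1),\qquad T(x)=x+h_0^7 .
\end{gathered}\tag{2.1}
$$

Let $\mathcal Z$ be a complex Banach space, and give $\mathbb C\times\mathcal Z$ the maximum norm. Put
$$\mathcal B=\{(x,\zeta):|x|<2,\ \|\zeta\|<1\},\qquad \mathcal B_0=\mathcal B\cap\{|x|<1/3\}.$$

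**Definition 2.1** ($\varepsilon$-systems). An *$\varepsilon$-system* with parameter $t$ is a collection $G$ of holomorphic maps $G_g:\mathcal B\to\mathbb C\times\mathcal Z$, $g\in\mathcal A$, such that $G_g$ is $\varepsilon$-close in the $C^1$ norm to $(x,\zeta)\mapsto(g(x),\zeta_g)$ for some constant $\zeta_g$ with $\|\zeta_g\|\le1/4$.

Words are read from right to left. For a word $w$, the composition $G_w$ is defined at those points for which every letter is applied inside $\mathcal B$.

**Theorem 3.** *Given $m\ge1$ and a small $\sigma>0$, one can choose $h_0,\varepsilon>0$ so that the following holds. To each $\varepsilon$-system are associated $\gamma\in\mathbb C$, $\alpha\in\mathbb C^m$ and a holomorphic map $\Phi=(\Phi^x,\Phi^\zeta):\mathbb D(1/3)\to\mathcal B$ with*
$$|\gamma-1|\le\sigma,\qquad|\alpha_j-e^{t_j}|\le\sigma,\qquad|\Phi^x(u)-u|\le\sigma,\qquad\|\Phi^\zeta\|\le1/2 .$$
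*For every polynomial $P\in\mathbb Z[\frac12][X_1,\dots,X_m]$ there are words $w_n$, independent of $G$, such that*
$$G_{w_n}(p)\longrightarrow\Phi\big(\gamma P(\alpha)\big)$$
*uniformly in $p\in\mathcal B_0$ and in all $\varepsilon$-systems with $|P(\alpha)|\le1/5$.*

*If $G$ depends continuously or holomorphically on a parameter, then so do $\gamma,\alpha,\Phi$. If $G$ commutes with a complex conjugation, then they are real.*

We prove this in Section 4. The variable $\zeta$ is handled by the following lemma.

**Lemma 2.2.** *Let $h_0<1/3$ and $\varepsilon<h_0/2$. If $G_w(p)$ and $G_w(p')$ have the same $x$-coordinate, then their distance is at most $2\varepsilon^{|w|}$, where $|w|$ is the length of $w$.*

*Proof.* Every model map satisfies $|g(x)-g(x')|\ge h_0|x-x'|$ on $\mathbb D(2)$. Let $(\delta x,\delta\zeta)$ be the difference of the two orbits at some time, and assume it is not zero. If $|\delta x|\ge\|\delta\zeta\|$, then after one step $|\delta x|$ is at least $h_0-\varepsilon$ times its previous value, while $\|\delta\zeta\|$ is at most $\varepsilon$ times that value. So the inequality persists and $\delta x$ never vanishes, contrary to the assumption. Hence $|\delta x|<\|\delta\zeta\|$ at all times, and each step multiplies $\|\delta\zeta\|$ by at most $\varepsilon$. ∎

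## 3. Gate sets

### 3.1. Definition and rules of computation

For a locally univalent function $g$, let $\mathfrak n g=g''/g'$ be its nonlinearity. Call the letters $S,T,\bar Z$ *narrow* and the others *wide*.

Consider holomorphic functions indexed by $\mathcal A$ and denoted by the same letters. The wide ones are defined on $\mathbb D(1)$ and the narrow ones on $\mathbb D(h)$. Put
$$\kappa=Z'(0),\qquad\alpha_j=A_j'(0),\qquad\beta=\mathfrak nS(0),\qquad r=T(0),\qquad\gamma=r/\kappa^7 .$$
The *nominal multipliers* are
$$\mu_D=2,\quad\mu_E=3,\quad\mu_Z=\kappa,\quad\mu_{A_j}=\alpha_j,\quad\mu_{\bar g}=1/\mu_g,\quad\mu_R=-1,\quad\mu_S=\mu_T=1 .$$

**Definition 3.1** (Gate sets). These functions form a *gate set of scale $h$ and tolerance $\sigma$* if

- **(G1)** $g'(0)=\mu_ge^{\xi_g}$ with $|\xi_g|\le h^6$;
- **(G2)** $R(0)=0$, and $|g(0)|\le h^{15}$ for $g\ne T$;
- **(G3)** $|\mathfrak ng|\le h$ for wide $g$, while $|\mathfrak n\bar Z|\le1$, $|\mathfrak nT|\le1$ and $|\mathfrak nS-\beta|\le1$;
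- **(G4)** $|\kappa/h-1|$, $|\gamma-1|$ and $|\beta-\frac14|$ are at most $\sigma$, and $|\log\alpha_j|\le\frac12+\sigma$.

By definition $\xi_Z=\xi_{A_j}=0$. Let $\xi$ be the vector of the remaining $\xi_g$.

We identify a word $W$ with the corresponding composition. Let $\mu_W$ be the product of the $\mu_g$ over its letters, and $\xi_W$ the sum of the $\xi_g$. Thus $\xi_W$ is a linear form in $\xi$ with integer coefficients that depend only on the word. Put
$$\operatorname{err}W=\log\big(W'(0)/\mu_W\big).$$

Throughout this section, $\sigma\le1/10$ and $h$ is small. The constants in $O(\cdot)$ and the constants $c>0$ depend only on the words involved.

All estimates follow from three rules. If $|\mathfrak ng|\le\nu$ on a disc centered at $0$ and $\nu|u|\le1$, then
$$
\frac{g'(u)}{g'(0)}=1+O(\nu|u|),\qquad g(u)=g(0)+g'(0)u\,\big(1+O(\nu|u|)\big),\qquad \mathfrak n(g\circ g_1)=(\mathfrak ng\circ g_1)\,g_1'+\mathfrak ng_1 .\tag{3.1}
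$$
The *depth* at a letter of a word is the number of $Z$'s minus the number of $\bar Z$'s applied before it. At depth $j$, the derivative of the part already applied is of order $h^j$. Hence a wide letter at depth $j$ contributes $O(h^{j+1})$ to $\mathfrak nW$, and a narrow one contributes $O(h^j)$.

The Schwarz lemma and (G3) also give
$$|\mathfrak nS(u)-\beta|\le|u|/h.\tag{3.2}$$

### 3.2. Reproducing lemma

Put $\rho_g^+=2$ for wide $g$ and $\rho_g^+=0.6h$ for narrow $g$.

**Lemma 3.2** (Reproducing lemma). *There are $\sigma_*,h_*>0$ and words $W_g$, $g\in\mathcal A$, each having $R$ as its leftmost letter and containing $R$ at least twice, such that the following holds for every gate set with $h\le h_*$ and $\sigma\le\sigma_*$.*

*(a) $W_g$ is defined for $|u|<|\kappa|^2\rho_g^+$. Along these orbits, each letter is evaluated within $0.9$ times the radius of its domain, and each subword has derivative $O(h^{-8})$.*

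*(b) Let $g^+$ be holomorphic functions on $\mathbb D(\rho_g^+)$ with $|g^+(u)-\kappa^{-2}W_g(\kappa^2u)|\le h^{29}$. Then $R^+$ has a unique fixed point $b$, with $b=O(h^{22})$, and the functions $g^+(u+b)-b$ form a gate set of scale $h/2$. Its quantities $\kappa/h,\gamma,\beta,\alpha_j$ differ from the old ones by $O(h)$, and so does its tolerance.*

The lemma follows from the next three lemmas. The first corrects the values at $0$.

**Lemma 3.3.** *For every paired letter $g$ there is a word $g^\sharp$ with nominal multiplier $\mu_g$ such that*
$$g^\sharp(0)=O(h^{20}),\qquad\operatorname{err}g^\sharp=\xi_{g^\sharp}+O(h^7).$$
*Moreover, $\mathfrak ng^\sharp=O(h)$ on $\mathbb D(c)$ for $g\ne\bar Z$, and $\mathfrak n\bar Z^\sharp=O(1)$ on $\mathbb D(ch)$.*

The second corrects the multipliers.

**Lemma 3.4** (Feedback). *For every real linear form $\ell$ in $\xi$ and every $\delta>0$ there is a word $K$ with $\mu_K=1$, having $R$ as its leftmost letter and containing $R$ at least twice, such that*
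$$K(0)=O(h^{24}),\qquad|\operatorname{err}K-\ell(\xi)|\le\big(\delta+O(\sigma+h)\big)h^6,\qquad\mathfrak nK=O(1)\ \text{ on }\mathbb D(ch).$$
*Its depth stays between $0$ and $8$.*

The third rebuilds $S$ and $T$ at the next scale. For a word $W$, write $[W](u)=\kappa^{-2}W(\kappa^2u)$.

**Lemma 3.5.** *There are words $\hat S,\hat T$ with nominal multiplier $1$, whose depth stays between $-2$ and $0$, such that $\operatorname{err}\hat g=\xi_{\hat g}+O(h^7)$ for $g=S,T$, and*
$$[\hat S](0)=O(h^{18}),\qquad\mathfrak n[\hat S](0)=\beta+O(h),\qquad[\hat T](0)=2^{-7}r\,\big(1+O(h^6)\big).$$
*On $\mathbb D(0.6h)$ one has $|\mathfrak n[\hat S]-\beta|\le0.6+O(h)$ and $|\mathfrak n[\hat T]|\le0.5+O(h)$.*

*Proof of Lemma 3.3.* Define
$$C_g=R\bar DDR\;\bar D\,(g\bar g)(gR\bar gR)\,D,\qquad g^\sharp=RC_gRg .$$
First replace every letter $g$ by the affine map $u\mapsto\mu_gu+g(0)$. Then $g\bar g$ and $gR\bar gR$ are the translations by $g(0)+\mu_g\bar g(0)$ and $g(0)-\mu_g\bar g(0)$. Their product is the translation by $2g(0)$. Placing it between $\bar D$ and $D$ gives the translation by $g(0)+\bar D(0)+D(0)/2$. The word $R\bar DDR$ is the translation by $-\bar D(0)-D(0)/2$. Thus $C_g$ is the translation by $g(0)$, and $g^\sharp$ fixes $0$.

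Now return to the true functions. The depth takes only the values $0,1$ for $g=Z$, only the values $-1,0$ for $g=\bar Z$, and only the value $0$ otherwise. So every term in the above computation is $O(h^{14})$. By (G1) and (3.1), each term acquires a relative error $O(h^6)$. This gives $g^\sharp(0)=O(h^{20})$. The orbit of $0$ stays of size $O(h^{14})$, which gives the formula for $\operatorname{err}g^\sharp$.

Finally, the only narrow letter that can occur is $\bar Z$. It occurs at depth $1$ in $Z^\sharp$ and at depth $0$ in $\bar Z^\sharp$. The bounds on the nonlinearity follow. ∎

For $\lambda=\pm2^i3^j$ with $i,j\in\mathbb Z$, let $M_\lambda$ be a shortest word in $D^\sharp,\bar D^\sharp,E^\sharp,\bar E^\sharp$ with nominal multiplier $|\lambda|$, followed by $R$ if $\lambda<0$. On $\mathbb D(c)$ we have
$$M_\lambda(u)=\lambda u\,\big(1+O(h^6+h|u|)\big)+O(h^{20}),\qquad\mathfrak nM_\lambda=O(h).\tag{3.3}$$
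For a word $W$, put $W^{(\lambda)}=M_\lambda WM_{1/\lambda}$.

*Proof of Lemma 3.4.*

*Step 1: measuring the errors.* Put $\bar T=RTR$. A *probe* is one of the words
$$\bar TWT\quad\text{with }W\in\{\emptyset,\ RR,\ S,\ \bar DD,\ \bar EE,\ \bar ZZ,\ \bar A_jA_j\},\qquad\bar D\bar T^2DT,\qquad\bar E\bar T^3ET .$$
Each probe $V$ has nominal multiplier $1$. It would fix $0$ if $\xi$ vanished, all letters were affine, and $g(0)=0$ for $g\neq T$.

The orbit of $0$ under $V$ has size $O(r)=O(h^7)$. In the value $V(0)$, the nonlinear terms contribute $O(r^2)$. The values $g(0)$ with $g\ne T$ contribute $O(h^{14})$. The terms of second order in $\xi$ contribute $O(rh^{12})$. Therefore
$$V(0)=r\big(L_V(\xi)+O(h^7)\big)$$
for a real linear form $L_V$ depending only on $V$.

Direct computation gives $L_{\bar TWT}=\xi_T+\xi_R+\xi_W$. For the last two probes, $L_V$ is $\xi_D$, respectively $\xi_E$, plus a combination of $\xi_T$ and $\xi_R$. Hence the forms $L_V$ span the space of all real linear forms in $\xi$.

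*Step 2: amplification.* For a probe $V$ and $\lambda=\pm2^j$, $j\in\mathbb Z$, put $\Sigma=(\bar Z^7VZ^7)^{(\lambda)}$. Since $r=\gamma\kappa^7$, and since the values $g(0)$ of the outer letters contribute only $O(h^{15-7})$, we get
$$s:=\Sigma(0)=\lambda\gamma L_V(\xi)+O(h^7)=O(h^6).$$
All narrow letters of $\Sigma$ occur at depth at least $1$, so $\mathfrak n\Sigma=O(h)$ on $\mathbb D(ch)$. Along the orbit of $0$, narrow letters are evaluated at points $O(h^7)$ and wide letters at points $O(h^6)$. Hence $\operatorname{err}\Sigma=\xi_\Sigma+O(h^7)$.

*Step 3: from a translation to a multiplier.* Define
$$K_0=S\Sigma,\qquad K_{i+1}=RK_iRK_i .$$
Follow the orbit of $0$ under $K_1=RS\Sigma RS\Sigma$. The first $\Sigma$ sends it to $s$. By (3.2),
$$\log S'(s)=\xi_S+\beta s+O(h^{11}).$$
After $RS$ the point is $-s+O(h^{12})$, and the second $\Sigma$ sends it to $O(h^{12})$. Thus
$$K_1(0)=O(h^{12}),\qquad\operatorname{err}K_1=\xi_{K_1}+\beta s+O(h^7).$$

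For $i\ge1$ we have $\operatorname{err}K_i=O(h^6)$ and $\mathfrak nK_i=O(1)$. Since $R(0)=0$, rules (3.1) give
$$K_{i+1}(0)=O\big(h^6|K_i(0)|\big),\qquad\operatorname{err}K_{i+1}=2\operatorname{err}K_i+2\xi_R+O(h^{12}).$$
By (G4), $4\beta\gamma=1+O(\sigma)$. Consequently
$$K_3(0)=O(h^{24}),\qquad\operatorname{err}K_3=\xi_{K_3}+\lambda L_V(\xi)+O\big((\sigma+h)h^6\big).\tag{3.4}$$

*Step 4: all linear forms can be reached.* Let $\mathcal S$ be the additive semigroup generated by the forms $\xi_{K_3}+\lambda L_V$, for all $V$ and $\lambda=\pm2^j$. Composing the corresponding words $K_3$ proves the lemma for every $\ell\in\mathcal S$, with $\delta=0$. It remains to show that $\mathcal S$ is dense.

The length of $K_3$ grows linearly in $|j|$, so the coefficients of $\xi_{K_3}$ are $O(1+|j|)$, uniformly in $j$. Letting $j\to+\infty$, we find elements of $\mathcal S$ with directions arbitrarily close to those of $\pm L_V$. Hence $\mathcal S$ spans the whole space with non-negative coefficients.

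It follows that $\overline{\mathcal S}$ is a group. Indeed, given $\ell\in\mathcal S$, write $-\ell=\sum c_i\ell_i$ with $c_i\ge0$ and $\ell_i\in\mathcal S$. By Dirichlet's theorem there is $n\ge2$ such that all $nc_i$ are as close as we wish to integers $n_i\ge0$. Then $(n-1)\ell+\sum n_i\ell_i\in\mathcal S$ is close to $-\ell$.

Changing $\lambda=2^j$ to $-2^j$ adds a fixed number of letters $R$ to $K_3$. Subtracting the two forms, we see that $\overline{\mathcal S}$ contains $2^{j+1}L_V-q\xi_R$ for all $j\in\mathbb Z$, with $q$ independent of $j$. Subtracting again for consecutive $j$, it contains all $2^jL_V$. By Step 1, $\overline{\mathcal S}$ is the whole space. ∎

*Proof of Lemma 3.5.* The triple $(\lambda_1,\lambda_2,\lambda_3)=(\frac32,\frac32,-3)$ satisfies
$$\textstyle\sum\lambda_i=0,\qquad\sum\lambda_i^{-1}=1,\qquad\sum\lambda_i^{-2}=1 .$$
Next, start with the number $2^{-7}$ and repeatedly replace every number $\lambda$ by the pair $3\lambda,-2\lambda$. This keeps the sum and multiplies the sum of the $|\lambda|^{-1}$ by $5/6$. After finitely many rounds we obtain numbers $\lambda_i'$ with
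$$\textstyle\sum\lambda_i'=2^{-7},\qquad\sum|\lambda'_i|^{-1}\le\frac12 .$$
In particular $|\lambda_i'|\ge2$. Put
$$\hat S=(Z^\sharp)^2\Big(\prod_iS^{(\lambda_i)}\Big)(\bar Z^\sharp)^2,\qquad\hat T=(Z^\sharp)^2\Big(\prod_iT^{(\lambda_i')}\Big)(\bar Z^\sharp)^2 .$$

The rescaled functions $[\hat S]$ and $[\hat T]$ are obtained by placing the middle products between $u\mapsto(\bar Z^\sharp)^2(\kappa^2u)$ and $u\mapsto\kappa^{-2}(Z^\sharp)^2(u)$. By Lemma 3.3, each of these two maps has value $O(h^{18})$ at $0$, derivative $1+O(h^6)$ at $0$, and nonlinearity $O(h)$.

By (3.3), for $u=O(h^{15})$ we have $S^{(\lambda)}(u)=u+\lambda S(0)+O(h^{20})$. For $u=O(h^7)$ we have $T^{(\lambda)}(u)=u+\lambda r+O(h^{13})$. These give the values of $[\hat S]$ and $[\hat T]$ at $0$. Along the orbit of $0$ all letters are evaluated at points $O(h^7)$, which gives the formulas for $\operatorname{err}$.

For $|u|<0.6h$, the letter $S$ in the $i$-th factor is evaluated at a point $u_i$ with $|u_i|\le(0.6+O(h))h/|\lambda_i|$. Also,
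$$\mathfrak n[\hat S](u)=\sum_i\lambda_i^{-1}\,\mathfrak nS(u_i)+O(h).$$
By (3.2), this differs from $\beta$ by at most $0.6\sum\lambda_i^{-2}+O(h)=0.6+O(h)$. For $u=0$ we have $u_i=O(h^{15})$, so the difference is $O(h)$. The same formula for $\hat T$, together with $|\mathfrak nT|\le1$, gives $|\mathfrak n[\hat T]|\le\frac12+O(h)$. ∎

*Proof of Lemma 3.2.* Let $\hat S,\hat T$ be as in Lemma 3.5. Put $\hat R=R$, $\hat Z=Z^\sharp\bar D^\sharp$ and $\hat{\bar Z}=D^\sharp\bar Z^\sharp$, and put $\hat g=g^\sharp$ for the other letters. The nominal multipliers are unchanged, except that $\kappa$ becomes $\kappa/2$. In every case $\operatorname{err}\hat g=\xi_{\hat g}+O(h^7)$.

Let $K_g$ be given by Lemma 3.4 with $\ell=-\xi_{\hat g}$ and $\delta=2^{-10}$, and define
$$W_g=K_g\,\hat g .$$
The words are now fixed, and we choose $\sigma_*$ and $h_*$ afterwards.

On the disc in (a), $\hat g$ takes values of size $O(h^2)$, which lie well inside the domain of $K_g$. Part (a) follows from the bounds on orbits and depths obtained above.

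For (b), we list the properties of the functions $[W_g]$.

- *Multipliers.* We have $|\operatorname{err}W_g|\le(2^{-10}+O(\sigma+h))h^6$. This is at most $2^{-9}h^6$ when $\sigma_*$ and $h_*$ are small.
- *Values at $0$.* We have $[W_R](0)=O(h^{22})$ and $[W_T](0)=2^{-7}r(1+O(h^6))$. For all other letters, $[W_g](0)=O(h^{18})$.
- *Nonlinearities.* Rescaling multiplies nonlinearities by $\kappa^2$. So $\mathfrak n[W_g]=O(h^2)$ for wide $g$, and $\mathfrak n[W_{\bar Z}]=O(h)$. For $S$ and $T$, the factor $K_g$ adds only $O(h^2)$ to the bounds of Lemma 3.5.

By the Cauchy estimates, passing from $[W_g]$ to $g^+$ changes the first two derivatives by $O(h^{27})$ on slightly smaller discs. Since $R^+$ is close to $u\mapsto-u$, it has a unique fixed point $b$, and $b=O(h^{22})$. Moving the origin to $b$ changes the values at $0$, the logarithms of the multipliers and $\mathfrak nS^+(0)$ by $O(h^{21})$.

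So (G2) and (G3) hold at scale $h/2$. The logarithm of each new multiplier is within $2^{-8}h^6$ of that of $\mu_{\hat g}$. Each new $\xi_g$ is a sum of at most two such errors, so $|\xi_g|\le2^{-7}h^6<(h/2)^6$. This is (G1).

Finally, the new $\kappa$ is $\frac\kappa2(1+O(h^6))$ and the new $r$ is $2^{-7}r(1+O(h^6))$. Hence $\kappa/h$ and $\gamma$ change by $O(h^6)$, as do the $\alpha_j$. By Lemma 3.5, $\beta$ changes by $O(h)$. ∎

## 4. Iterating the reproducing lemma. Proof of Theorem 3

Put $h_n=2^{-n}h_0$, $\vartheta_0=1$ and $\vartheta_{n+1}=h_n^{11}\vartheta_n$. Define words by $w_{g,0}=g$, and obtain $w_{g,n+1}$ by substituting $w_{g',n}$ for each letter $g'$ of $W_g$. These words do not depend on the system, and $|w_{R,n}|\ge2^n$.

Since $\log(1/\vartheta_n)$ grows only quadratically in $n$, we can choose $\varepsilon$, after $h_0$, so small that
$$4\varepsilon^{2^n}<\vartheta_{n+1}\qquad\text{for all }n\ge0.\tag{4.1}$$

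### 4.1. Nested tubes

**Proposition 4.1.** *Let $h_0$, and then $\varepsilon$, be sufficiently small. For every $\varepsilon$-system and every $n$ there are an affine coordinate $u$ on the $x$-line and a holomorphic map $\iota_n:\mathbb D(4)\to\mathcal Z$ with the following properties. Write*
$$\mathcal T_n(\varrho,\vartheta)=\{(u,\zeta):|u|<\varrho,\ \|\zeta-\iota_n(u)\|<\vartheta\},$$
*and let $\varrho_g=1$ for wide $g$ and $\varrho_g=h_n$ for narrow $g$.*

- **(T1)** *$G_{w_{g,n}}$ is defined on $\mathcal T_n(\varrho_g,\vartheta_n)$ and maps it into $\mathcal T_n(4,\vartheta_n/2)$.*
- **(T2)** *The $u$-coordinate of the image of $(u,\zeta)$ is within $h_n^{40}$ of its value $g_n(u)$ at $\zeta=\iota_n(u)$.*
- **(T3)** *The functions $g_n$ form a gate set of scale $h_n$ and tolerance $O(h_0)$.*

*Proof.* For $n=0$, take $\iota_0=0$ and $u=x-b_0$, where $b_0=O(\varepsilon)$ is the fixed point of the first component of $x\mapsto G_R(x,0)$. The model (2.1) is a gate set with $\xi=0$, $\gamma=1$ and $\beta=\frac14$. So (T1)–(T3) hold for small $\varepsilon$.

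Assume they hold for $n$, and write $h=h_n$. The function $R_n$ is close to $u\mapsto-u$. Hence the image of the graph of $\iota_n$ under $G_{w_{R,n}}$ contains the graph of a holomorphic map $\iota^+$ over $\mathbb D(1/2)$. By (T1), $\|\iota^+-\iota_n\|<\vartheta_n/2$. By Lemma 2.2 and (4.1),

> $(*)$ every point with $|u|<1/2$ in the image of $G_{w_{R,n}}$ is within $\vartheta_{n+1}/2$ of the graph of $\iota^+$ in the $\zeta$-direction.

Apply $G_{w_{g,n+1}}$ to a point of $\mathcal T_n(|\kappa|^2\rho_g^+,\vartheta_n)$. Each letter of $W_g$ commits an error of at most $h^{40}$ in $u$. By Lemma 3.2(a), these errors are amplified by $O(h^{-8})$ at most. So the orbit stays in the required tubes, and its final $u$-coordinate is $W_g(u)+O(h^{32})$.

In the coordinate $u/\kappa^2$ this error is $O(h^{30})$. Let $g^+$ be the function obtained, in this coordinate, by starting on the graph of $\iota^+$. Lemma 3.2(b) applies to the $g^+$. We take $u/\kappa^2-b$ as the coordinate of level $n+1$, and $\iota^+$ written in this coordinate as $\iota_{n+1}$. This gives (T3), because the changes of tolerance add up to $O(\sum h_n)=O(h_0)$.

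For fixed $u$, the new coordinate of the image is holomorphic in $\zeta$ on the ball of radius $\vartheta_n/2$ about $\iota^+(u)$, where its oscillation is $O(h^{30})$. By the Schwarz lemma, its oscillation on the ball of radius $\vartheta_{n+1}$ is $O(h^{41})$, which is less than $(h/2)^{40}$. This is (T2).

Finally, the last letter applied in $W_g$ is $R$. So (T1) follows from $(*)$ and (T3). ∎

By Lemma 3.2, the quantities $\gamma_n$ and $\alpha_n=(\alpha_{1,n},\dots,\alpha_{m,n})$ of these gate sets converge uniformly. Their limits satisfy $\gamma=1+O(h_0)$ and $\alpha_j=e^{t_j}+O(h_0)$.

### 4.2. Completion of the proof

*Step 1: entering level $n$.* The word $w_{R,j}w_{Z,j}^3$ sends $\mathcal T_j(1/2,\vartheta_j)$ to points with $u=O(h_j^3)$. By $(*)$, these points lie in $\mathcal T_{j+1}(Ch_{j+1},\vartheta_{j+1})$ for a constant $C$. Applying these words for $j=0,\dots,n-1$ in turn, we get a word $w_n^{\rm in}$ that sends $\mathcal B_0$ into $\mathcal T_n(Ch_n,\vartheta_n)$.

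*Step 2: nearly-affine maps with prescribed translations.* Write $P$ as a sum of terms $\pm2^jX^\nu$, where $\nu$ is a multi-index. For each term take a word $M$ in $D,\bar D,R,A_1,\dots,A_m$ with nominal multiplier $\pm2^j\alpha_n^\nu$. Let $\bar M$ be obtained by reversing $M$ and replacing each paired letter by its partner. Let $V_P$ be the product of the words $MT\bar M$.

Consider the gate set of level $n$, with $h=h_n$. By (3.1), for $u=O(h^7)$,
$$V_P(u)=u+rP(\alpha_n)+O(h^{13}).$$
Here and below the constants depend on $P$. Suppose $|P(\alpha)|\le1/5$ and $n$ is large. Then for $u=O(h)$,
$$\bar Z^7V_PZ^7(u)=\gamma_nP(\alpha_n)+O(h).$$
This composition is defined, since the last $\bar Z$ is evaluated at a point of modulus less than $h/3$.

Let $w_n^P$ be obtained from $\bar Z^7V_PZ^7$ by substituting the words $w_{g,n}$. By (T1) and (T2), it sends $\mathcal T_n(Ch_n,\vartheta_n)$ to points of $\mathcal T_n(1/4,\vartheta_n)$ with $u=\gamma P(\alpha)+O(h_n)$.

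*Step 3: returning to level $0$.* Take a point of $\mathcal T_{j+1}(1/2,\vartheta_j/2)$ with coordinate $u$. It lies in the tube of level $j$. By (3.1), the word $w_{\bar Z,j}^2$ sends it to a point of $\mathcal T_j(4,\vartheta_j/2)$ whose level-$j$ coordinate is $u+O(h_j)$. Put
$$w_n^{\rm out}=w_{\bar Z,0}^2\,w_{\bar Z,1}^2\cdots w_{\bar Z,n-1}^2,\qquad\Phi_n=G_{w_n^{\rm out}} .$$
Since $\sum h_j=2h_0$ is small, $\Phi_n$ is defined on $\mathcal T_n(0.4,\vartheta_{n-1}/2)$. It takes values in $\mathcal B\cap\{\|\zeta\|\le1/2\}$, and its $x$-component is $u+O(h_0)$.

By the Schwarz lemma, its oscillation in $\zeta$ on the thinner tube $\mathcal T_n(0.4,\vartheta_n)$ is $O(h_n^{11})$. By the Cauchy estimates, the maps $u\mapsto\Phi_n(u,\iota_n(u))$ are uniformly Lipschitz on $\mathbb D(0.35)$. Hence, for $(u,\zeta)\in\mathcal T_{n+1}(1/3,\vartheta_{n+1})$,
$$\Phi_{n+1}(u,\zeta)=\Phi_n(u,\iota_n(u))+O(h_n).$$
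So there is a holomorphic map $\Phi$ on $\mathbb D(1/3)$ with $\Phi_n(u,\zeta)=\Phi(u)+O(h_n)$ on $\mathcal T_n(1/3,\vartheta_n)$.

The words $w_n=w_n^{\rm out}\,w_n^P\,w_n^{\rm in}$ have the required property, and the bounds in Theorem 3 hold when $h_0$ is small compared with $\sigma$. All objects were obtained from $G$ by compositions, the implicit function theorem and uniform limits. This gives the assertions on parameter dependence and reality. ∎

## 5. Berger domains

Take $m=2k+1$ and a small $\sigma>0$. Let $h_0$ and $\varepsilon$ be given by Theorem 3. A further constant $\theta>0$ will be taken small compared with all of these.

### 5.1. The open set $\mathcal U$

Use coordinates $(x,y,z)\in\mathbb C\times\mathbb C\times\mathbb C^{d-2}$. Add two letters $O$ and $F$ to $\mathcal A$. For all letters $i$, choose distinct $y_i\in[-\frac12,\frac12]$ and distinct $z_i\in[-\frac14,\frac14]^{d-2}$, with $y_O=0$ and $z_O=0$.

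Near the height $y_i$ write $y=y_i+\theta v$. For $t=(t_0,t_1,\dots,t_m)\in\mathbb D(1/2)^{m+1}$, the model map is given there by
$$
\begin{aligned}
(x,v,z)&\mapsto\big(g(x),\ v,\ z_g+\theta^2J_gz\big)&&\text{for }i=g\in\mathcal A,\\
(x,v,z)&\mapsto\big(\theta^2x,\ v,\ \theta^2z\big)&&\text{for }i=O,\\
(x,v,z)&\mapsto\big(v,\ t_0+x+v^2,\ z_F+\theta^2J_Fz\big)&&\text{for }i=F .
\end{aligned}\tag{5.1}
$$
The right-hand sides are in the coordinates $(x,y,z)$, and $g$ is given by (2.1). The $J_i$ are diagonal matrices with entries $\pm1$, chosen so that the maps preserve orientation for $t=0$.

Let $\Pi_i$ be the closed polydisc of radius $4$ in the variables $(x,v,z)$. Call a map *admissible with parameter $t$* if it is holomorphic and $\theta^3$-close to (5.1) on every $\Pi_i$.

We rescale the coordinates so that the whole construction takes place in a small ball of the torus and the $\Pi_i$ lie in $\{|\operatorname{Im}|<\rho\}$. All estimates below refer to the coordinates before rescaling.

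**Lemma 5.1.** *There are a ball $\mathcal U\subset\mathcal E$, centered at a real map and whose real elements are diffeomorphisms of $\mathbb T^d$, and periodic entire maps $V_t$, such that $f+V_t$ is admissible with parameter $t$ for all $f\in\mathcal U$. The maps $V_t$ depend holomorphically on $t$, are real for real $t$, and $V_0=0$.*

*Proof.* Let $Q_i$ be the real cube of half-side $10d$ in the variables $(x,v,z)$. For small $\theta$ the cubes $Q_i$ are disjoint. For $t=0$, the maps (5.1) embed them, preserving orientation, with disjoint images. By the disc theorem [Hir76, Chapter 8], these embeddings extend to a compactly supported diffeomorphism of $\mathbb R^d$. After rescaling, this gives a smooth diffeomorphism $f_0$ of the torus.

Convolve the periodic map $f_0-\mathrm{id}$ with the normalized Gaussian $e^{-N|\cdot|^2}$ in the variables $(x,y/\theta,z)$. The result is periodic, entire and real, and it converges to $f_0-\mathrm{id}$ in $C^1(\mathbb R^d)$ as $N\to\infty$.

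On $Q_i$, the map $f_0-\mathrm{id}$ coincides with an entire map of exponential type. The Gaussian convolutions of that entire map converge to it uniformly on $\Pi_i$. For $p\in\Pi_i$ and real $q\notin Q_i$ we have $|\operatorname{Re}p-q|^2-|\operatorname{Im}p|^2\ge\frac12|\operatorname{Re}p-q|^2\ge1$, so the contribution from outside $Q_i$ tends to zero. Thus we obtain a real entire map that is a diffeomorphism of $\mathbb T^d$ and is as close as we wish to the model on all $\Pi_i$. Let $\mathcal U$ be a small ball about it.

The difference between the models with parameters $t$ and $0$ is a combination of finitely many fixed maps, with coefficients $t_0$ and $e^{\pm t_j}-1$. Extend these fixed maps from the cubes by cut-off functions and smooth them in the same way. This gives $V_t$. ∎

### 5.2. The graph transform

Let $f$ be admissible. A *curve* is the graph $(x,z)=c(y)$ of a holomorphic map $c=(c^x,c^z)$ on $\mathbb D(1)$ with sup norm less than $3$.

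Let $i\ne F$. The point of $c$ at height $y_i+\theta v$ has an image of height $v+O(\theta^3)$. By Rouché's theorem, each height $y\in\mathbb D(1)$ is attained for exactly one $v\in\mathbb D(2)$. So the image of $c$ contains a graph $G_i(c)$ over $\mathbb D(1)$, which depends holomorphically on $(f,c)$. Moreover,
$$\theta/2\le\Big|\frac{d}{dy}\big(y_i+\theta v(y)\big)\Big|\le2\theta\qquad\text{on }\mathbb D(3/4).\tag{5.2}$$

Use the following coordinates on curves:
$$x(c)=c^x(0),\qquad\zeta(c)=\big(\theta^{-1/2}(c^x-c^x(0)),\ c^z\big).$$
Suppose $|x(c)|<2.5$ and $\|\zeta(c)\|<2$. Then $c^x(y_g+\theta v)=x(c)+O(\theta^{1/2})$, and the oscillation of this function for $v\in\mathbb D(2)$ is $O(\theta^{3/2})$. By (5.1), for $g\in\mathcal A$,
$$x(G_gc)=g(x(c))+O(\theta^{1/2}),\qquad\zeta(G_gc)=(0,z_g)+O(\theta),$$
with constants depending on $h_0$. By the Cauchy estimates, for small $\theta$ *the maps $G_g$, $g\in\mathcal A$, form an $\varepsilon$-system with parameter $(t_1,\dots,t_m)$.* Theorem 3 thus assigns $\gamma(f)$, $\alpha(f)$ and $\Phi_f$ to every admissible $f$.

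The map $f$ has a saddle fixed point $O$ near the origin. The transform $G_O$ sends all curves to curves of sup norm at most $4\theta^2$. So it is $C\theta^2$-Lipschitz on curves of norm at most $2$, with $C$ independent of $\theta$. Its fixed curve $c_O\in\mathcal B_0$ is the local unstable manifold of $O$.

For $\omega=(x,z)$ in the polydisc of radius $2$, let $c_\omega$ be the constant curve. For $y\in\mathbb D(3/4)$, let $\tau_N(\omega,y)$ be the height of the point of $c_\omega$ that follows the word $O^N$ and arrives at height $y$. By (5.2), $\tau_N$ converges uniformly to a function $\tau(\omega)=O(\theta)$. The graph of $\tau$ is the local stable manifold of $O$.

### 5.3. Tangencies and sinks

Let $c\in\mathcal B_0$ and $v\in\mathbb D(1)$. Apply $f$ to the point of $c$ at height $y_F+\theta v$. Denote the $(x,z)$-part of the image by $\omega_c(v)$ and its height by $Y_c(v)$. By (5.1),
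$$H_c(v):=Y_c(v)-\tau(\omega_c(v))=t_0+x(c)+v^2+O(\theta^{1/2}).$$
So $H_c$ has exactly one critical point in $\mathbb D(1/2)$, and it is non-degenerate. The critical value
$$\Delta(f,c)=t_0+x(c)+O(\theta^{1/2})\tag{5.3}$$
is holomorphic in $(f,c)$.

For every word $w$, the curve $G_w(c_O)$, when defined, lies in $W^u(O)$. Therefore, *if $f$ is real and $\Delta(f,G_w(c_O))=0$, then $O$ has a quadratic homoclinic tangency.*

The next lemma is the classical birth of a sink near a dissipative tangency [New74], in the holomorphic form that we need.

**Lemma 5.2.** *Let $w$ be a word in $\mathcal A$, and let $\mathcal K$ be a compact set of admissible maps for which $G_w$ maps $\mathcal B_0$ into itself. For large $N$ there are continuous functions $\Delta_N$ on $\mathcal K$ that converge uniformly to $\Delta(f,G_w(c_O))$. They are holomorphic along holomorphic families in $\mathcal K$ and real at real maps. If $f$ is real and $\Delta_N(f)=0$, then $f$ has a sink of period $N+|w|+1$, which depends continuously on such $f$.*

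*Proof.* Put $c=G_w(c_O)$ and $\varphi_N(\omega)=G_wG_O^N(c_\omega)$. Then $\varphi_N-c$ and its derivative in $\omega$ are $O((C\theta^2)^N)$ on the polydisc of radius $3/2$. In this proof the constants in $O(\cdot)$ may depend on $\theta$ and $w$.

Let $\tau_N^w(\omega,v)$ be the height of the point of $c_\omega$ that follows $O^N$, then $w$, and arrives at height $y_F+\theta v$. By (5.2), $\tau_N^w\to\tau$ uniformly and
$$|\partial_v\tau_N^w|\ge(\theta/2)^{N+|w|+1}.$$
So $(\omega,v)$ are local coordinates for these initial points. In these coordinates the return map $f^{N+|w|+1}:(\omega,v)\mapsto(\bar\omega,\bar v)$ is given by
$$\bar\omega=\omega_{\varphi_N(\omega)}(v),\qquad H_N(\omega,v,\bar v):=Y_{\varphi_N(\omega)}(v)-\tau^w_N\big(\omega_{\varphi_N(\omega)}(v),\bar v\big)=0 .$$

The functions $H_N$ converge uniformly to $H_c(v)$. Consider the system
$$\omega=\omega_{\varphi_N(\omega)}(v),\qquad(\partial_vH_N)(\omega,v,\bar v)\big|_{\bar v=v}=0 .$$
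It converges to the system $\omega=\omega_c(v)$, $H_c'(v)=0$, which has a unique and non-degenerate solution. So for large $N$ it has a unique nearby solution $(\omega,v)$, which is real when $f$ is real. Let $\Delta_N=H_N(\omega,v,v)$ at this solution.

If $\Delta_N=0$, the solution is a fixed point of the return map. At this point $\partial_vH_N=0$, $\partial_\omega H_N=O((C\theta^2)^N)$ and $|\partial_{\bar v}H_N|\ge(\theta/2)^{N+|w|+1}$. Hence the derivative of the return map has the form
$$d\bar\omega=o(1)\,d\omega+O(1)\,dv,\qquad d\bar v=O\big((2C\theta)^N\big)\,d\omega .$$
Since $2C\theta<1$, its eigenvalues tend to zero as $N\to\infty$. The orbit visits $\Pi_F$ exactly once, so its least period is $N+|w|+1$. ∎

### 5.4. Proof of Theorems 1 and 2

We need a standard general position fact.

**Lemma 5.3.** *Every real polynomial map $\mathbb C^k\to\mathbb C^{2k+1}$ can be approximated, uniformly on compact sets, by real polynomial maps $p$ such that every real polynomial on $\mathbb C^k$ has the form $P\circ p$ with $P$ a real polynomial.*

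*Proof.* Work in the space of polynomial maps of degree at most $N$, where $N\ge2$ is at least the degree of the given map. Each of the following requirements imposes $2k+1$ independent linear conditions on $p$:

- $p$ identifies a given pair of distinct points;
- $Dp$ kills a given tangent direction at a given point;
- the degree-$N$ part of $p$ vanishes on a given line through $0$.

The given data range over varieties of dimensions $2k$, $2k-1$ and $k-1$. So, outside a proper algebraic subset, $p$ is a proper injective immersion. The real maps outside this subset are dense among real maps.

Such a map $p$ is an isomorphism onto a smooth closed algebraic subvariety. Hence every polynomial has the form $P\circ p$. If $p$ and the polynomial are real, we may replace the coefficients of $P$ by their real parts. ∎

For an admissible $f$ and $|u|<1/4$, put
$$\Delta_\infty(f,u)=\Delta\big(f,\Phi_f(\gamma(f)u)\big).$$
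By Theorem 3 and (5.3), for $f\in\mathcal U$,
$$\Delta_\infty(f+V_t,u)=t_0+u+O(\sigma),\qquad\log\alpha_j(f+V_t)=t_j+O(\sigma),\tag{5.4}$$
with absolute constants. By the Cauchy estimates, the error terms are $O(\sigma)$-Lipschitz in $(t,u)$ for $|t_j|\le1/4$ and $|u|\le1/5$.

Fix a family $(f_a)\in\mathcal U_\Omega$ and a small $\delta>0$.

*Step 1: choice of the polynomial.* By (5.4), the equation $\Delta_\infty(f_a,u)=0$ has a unique solution $u=X(a)$ in $\mathbb D(1/5)$, and $X(a)=O(\sigma)$. The functions $X(a)$ and $\alpha(f_a)$ are continuous on $\Omega$, holomorphic in its interior, and real on $\Omega_{\mathbb R}$. Since $\Omega$ is convex, they are uniform limits of real polynomials.

By Lemma 5.3 there are a real polynomial map $p:\mathbb C^k\to\mathbb C^m$ and a real polynomial $P$ with
$$|p(a)-\alpha(f_a)|<\delta,\qquad|P(p(a))-X(a)|<\delta\qquad\text{on }\Omega .$$
After a small change of its coefficients, $P$ has dyadic coefficients and these inequalities still hold.

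*Step 2: fixing the multipliers.* Write $t=(t_0,t')$. For $a\in\Omega$ and $|t_0|\le1/8$, consider the equation
$$\alpha\big(f_a+V_{(t_0,t')}\big)=p(a).$$
By (5.4) and the contraction principle, it has a unique solution $t'=t'(a,t_0)$ with $|t_j|\le1/4$. This solution is $O(\sigma)$-Lipschitz in $t_0$, and $t'(a,0)=O(\delta)$. It is continuous, holomorphic in the interior, and real for real $(a,t_0)$.

Let $f_{a,t_0}=f_a+V_{(t_0,t'(a,t_0))}$, and let $\mathcal K$ be the compact set of all these maps. On $\mathcal K$ we have $P(\alpha(f_{a,t_0}))=P(p(a))$. This value does not depend on $t_0$, and its modulus is less than $1/5$. By (5.4) and Step 1, the function
$$\Theta(a,t_0)=\Delta_\infty\big(f_{a,t_0},P(p(a))\big)$$
satisfies
$$\partial_{t_0}\Theta=1+O(\sigma),\qquad\Theta(a,0)=O(\delta).\tag{5.5}$$

*Step 3: the tangency.* Let $w_n$ be the words given by Theorem 3 for $P$. For large $n$, the map $G_{w_n}$ sends $\mathcal B_0$ into itself for all maps in $\mathcal K$, and
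$$\big|\Delta\big(f_{a,t_0},G_{w_n}(c_O)\big)-\Theta(a,t_0)\big|<\delta\qquad\text{for all }a\in\Omega,\ |t_0|\le1/8 .$$
Fix such an $n$. By (5.5) and Rouché's theorem, the function $t_0\mapsto\Delta(f_{a,t_0},G_{w_n}(c_O))$ has exactly one zero $t_0(a)$ in $\mathbb D(1/8)$. This zero is simple, and $t_0(a)=O(\delta)$ by (5.5). It is therefore continuous on $\Omega$, holomorphic in the interior, and real on $\Omega_{\mathbb R}$.

So $(f_{a,t_0(a)})$ is an analytic family at distance $O(\delta)$ from $(f_a)$, with a constant independent of $\delta$. For small $\delta$ it belongs to $\mathcal U_\Omega$. By Section 5.3, it has a quadratic homoclinic tangency for every $a\in\Omega_{\mathbb R}$, at a point depending continuously on $a$. This proves Theorem 2.

*Step 4: the sinks.* Apply Lemma 5.2 to $w_n$ and $\mathcal K$. For all large $N$ we have $|\Delta_N(f_{a,t_0})-\Theta(a,t_0)|<2\delta$. The argument of Step 3, applied to $\Delta_N$, gives an analytic family at distance $O(\delta)$ from $(f_a)$ along which $\Delta_N$ vanishes. This family has a sink of period $N+|w_n|+1$ for all $a\in\Omega_{\mathbb R}$.

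Let $\mathcal O_L\subset\mathcal U_\Omega$ be the set of families having a sink of period at least $L$ that exists for all $a\in\Omega_{\mathbb R}$ and depends continuously on $a$. We have just shown that $\mathcal O_L$ is dense. It is open, because sinks persist under $C^1$-small perturbations and $\Omega_{\mathbb R}$ is compact. The residual set $\bigcap_L\mathcal O_L$ has the properties stated in Theorem 1. ∎
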